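\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage,mathtools,amssymb,booktabs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Dh}{\widehat{\mathbf{D}}}
\newcommand{\DM}{\mathbf{DM}}
\newcommand{\Loc}{\mathbf{Loc}}
\newcommand{\Rep}{\mathbf{Rep}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
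\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\RG}{R\Gamma}

\begin{document}

\title{Fundamental Groupoids of Abstract Weil Cohomology Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kweon recovered singular, \'etale, and de Rham cohomology from the fundamental groupoids of Zariski open subsets. We show that, over an algebraically closed field of any characteristic, his construction yields every mixed Weil cohomology theory that vanishes above the dimension on smooth affine varieties.

An abstract Weil theory comes with no local systems, and the main task is to build them. We prove that the vanishing condition is necessary and sufficient for the constructible modules over the Weil spectrum to carry a stalkwise t-structure. This gives Tannakian fundamental groupoids. In characteristic $p$, every smooth affine variety is a $K(\pi,1)$ for them. We also show that such a theory is determined, up to extension of coefficients, by its restriction to the algebraic closure of the prime field, and that in characteristic $p$ it satisfies the hard Lefschetz theorem.
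\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of any characteristic. Kweon \cite{Kw} attaches a cohomology theory to a system of fundamental groupoids $\mathfrak G(U)$ on the Zariski open subsets $U$ of a variety. A sheaf in his sense assigns to each $U$ a representation of $\mathfrak G(U)$, and cohomology is derived from invariant global sections. He obtains singular, \'etale, and de Rham cohomology in this way, and he asks whether one can also reach $p$-adic cohomology, or even a universal cohomology theory \cite[\S8]{Kw}. Each of his comparisons begins with a groupoid that was already known. We go in the opposite direction: we begin with an abstract cohomology theory and construct its groupoid.

Let $K$ be a field of characteristic $0$. By a \emph{Weil theory} we mean a $K$-linear mixed Weil theory in the sense of Cisinski--D\'eglise \cite{CD1}. This is a presheaf $E$ of commutative differential graded $K$-algebras on smooth affine $k$-schemes that satisfies Nisnevich excision and the K\"unneth formula, and for which $\Spec k$, $\A^1$, and $\Gm$ have the Betti numbers of a point, a point, and a circle. Its cohomology $H^\bullet_E$ extends canonically to all varieties.

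\begin{definition}
A Weil theory $E$ has the \emph{affine Lefschetz property} if $H^i_E(X)=0$ for every smooth affine variety $X$ and every $i>\dim X$.
\end{definition}

The classical theories have this property, for the following reasons.

\begin{center}
\begin{tabular}{cc}
\toprule
\textbf{Weil Theory} & \textbf{Source of the Vanishing}\\
\midrule
singular & Andreotti--Frankel theorem\\
$\ell$-adic & Artin's vanishing theorem\\
de Rham & length of the de Rham complex\\
rigid & length of the Monsky--Washnitzer complex\\
\bottomrule
\end{tabular}
\end{center}

Our first theorem says that nothing else about these theories is needed.

\begin{theorem}[see Proposition~\ref{prop:tannakian} and Theorem~\ref{thm:comparison}]\label{intro:comparison}
Let $E$ be a Weil theory with the affine Lefschetz property. Every connected variety $X$ has a neutral Tannakian category $\Loc(X)$ of $E$-local systems, functorial in $X$, and hence a fundamental groupoid $\Pi_1^E(X)$. Let $H^\bullet_\Pi$ be Kweon's cohomology for $\mathfrak G=\Pi_1^E$. If $X$ is smooth, then the natural map
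\[ H^i_\Pi(X,\underline K)\to H^i_E(X) \]
is bijective in every degree. The same holds with coefficients in any $E$-local system.
\end{theorem}

In particular, Kweon's framework does produce a $p$-adic Weil cohomology, namely rigid cohomology. The groupoid that does so is not Nori's, and we make no claim about his conjecture on the latter.

The local systems come from motives. The theory $E$ is represented by a motivic ring spectrum, and the constructible modules over it form categories $\D(X)$ with six operations. Every closed point $x\in X$ gives a stalk functor $\D(X)\to D^b(K)$. The axioms do not say that an object with zero stalks is zero, or that a complex has cohomology sheaves. The following theorem provides both, and is the main result of the paper.

\begin{theorem}[see Theorems~\ref{thm:tstructure} and~\ref{thm:artin}]\label{intro:tstructure}
For a Weil theory $E$, the following are equivalent.
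\begin{enumerate}
\item The theory $E$ has the affine Lefschetz property.
\item For every variety $X$, the objects with stalks in degrees $\le0$ and the objects with stalks in degrees $\ge0$ form a bounded t-structure on $\D(X)$.
\end{enumerate}
In this case, $H^i(X,M)=0$ for every affine variety $X$, possibly singular, every $M$ in the heart, and every $i>\dim X$.
\end{theorem}

To pass from Theorem~\ref{intro:tstructure} to Theorem~\ref{intro:comparison}, we prove a Zariski local $K(\pi,1)$ property. In positive characteristic it holds globally on affine varieties.

\begin{theorem}[see Theorem~\ref{thm:kpi1}]\label{intro:kpi1}
Let $E$ have the affine Lefschetz property, and let $X$ be a smooth affine variety in characteristic $p>0$. Then
\[ H^i(\Pi_1^E(X),L)\xrightarrow{\sim}H^i(X,L) \]
for every $E$-local system $L$ and every $i\ge0$.
\end{theorem}

The construction also has consequences that do not mention groupoids.

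\begin{theorem}[see Theorems~\ref{thm:rigidity} and~\ref{thm:hardlefschetz}]\label{intro:rigidity}
Consider Weil theories over $k$ with the affine Lefschetz property.
\begin{enumerate}
\item If two of them agree over the algebraic closure of the prime field, then their cohomology functors become isomorphic after an extension of the coefficient field.
\item In characteristic $p>0$, each of them satisfies the hard Lefschetz theorem and gives the $\ell$-adic Betti numbers on smooth projective varieties.
\end{enumerate}
\end{theorem}

For singular cohomology, Theorem~\ref{intro:tstructure}(2) follows from Ayoub's identification of $\D(X)$ with complexes of sheaves of geometric origin \cite{Ay3}. That approach needs a theory of sheaves to compare with. General Weil theories are studied in \cite{CD1,Ay1,Ay2,BVK}, but to our knowledge no abelian category of coefficients had been constructed for them. Theorem~\ref{intro:kpi1} is the analogue, for all these theories at once, of Achinger's theorem for finite \'etale coefficients \cite{Ach}. The $K(\pi,1)$ property at the generic point is due to Beilinson \cite{Be1} for classical sheaves and to Abe--Caro \cite{AC} in the $p$-adic setting. Over $\overline{\mathbb F}_p$, Theorem~\ref{intro:rigidity}(2) is due to Katz--Messing \cite{KM}, and we deduce the general case from theirs.

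Several ideas in the proof are borrowed. We compute a stalk by \'etale neighborhoods of simplices, adapting Ayoub's formula for rigid analytic motives \cite{Ay1,Ay2} and Levine's tubular neighborhoods \cite{Le}. The resulting vanishing is one degree too weak. We recover that degree by passing to a tensor square, using a motivic case of Deligne's fiber functor for multiplicative convolution \cite[Ch.~30]{Ka}. Our generators are those of Beilinson's basic lemma \cite{Be1}; see also \cite{No}. Wild ramification is handled by Beilinson's construction of the singular support \cite{Be2}.

Section~\ref{sec:notation} collects notation and standard facts on motives. Section~\ref{sec:generic} constructs the t-structure over function fields, and Section~\ref{sec:constructible} extends it to varieties. Section~\ref{sec:kpi1} proves Artin vanishing and the $K(\pi,1)$ theorems. Section~\ref{sec:comparison} proves the comparison theorems, and Section~\ref{sec:questions} states two questions.

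\section{Notation}\label{sec:notation}

A variety is a reduced separated $k$-scheme of finite type. Its points are closed points unless we say otherwise. A statement holds for \emph{general} $x$ if it holds for all points of a dense open subset. Categories of motives are stable $\infty$-categories, and t-structures are indexed cohomologically.

We write $\DM(X)$ for Beilinson motives over $X$ \cite{CD2}. The Weil theory $E$ is represented by a commutative algebra $\mathcal E\in\DM(k)$ with $\mathcal E(1)\cong\mathcal E$. For a scheme $X$ of finite type over a field containing $k$, let $\Dh(X)$ be the category of $\mathcal E$-modules in $\DM(X)$, and let $\D(X)$ be its subcategory of compact objects. We trivialize Tate twists in these categories. The unit is $\one$, the tensor dual is $(-)^\vee$, and the Verdier dual is $\mathbb D$. We set $H^i(X,M)\coloneqq\Hom(\one,M[i])$, so that $H^i(X,\one)=H^i_E(X)$ for a variety $X$. For a structure map $a\colon X\to\Spec F$, we set
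\[ \RG(X,M)\coloneqq a_*M,\qquad \RG_c(X,M)\coloneqq a_!M,\qquad h(X)\coloneqq a_*\one. \]

We use the following facts. See \cite[Theorem~2.6.2]{CD1} for (D1), \cite[\S\S14, 15, 17.2]{CD2} for (D2) and (D3), and \cite{Ci,JY} for (D4). Fact (D5) is the usual consequence of de Jong's alterations.
\begin{enumerate}
\item[(D1)] The category $\D(k)$ is the category $D^b(K)$ of perfect complexes over $K$.
\item[(D2)] The categories $\D(X)$ have the six operations, with localization, smooth and proper base change, purity, and Verdier duality. The functor $\mathcal E\otimes-$ on constructible motives commutes with these operations, and its image generates $\D(X)$ as a thick subcategory.
\item[(D3)] The functor $\D$ inverts finite universal homeomorphisms, and turns cofiltered limits with affine transition maps into colimits. For a finite surjection $f$ of smooth connected schemes, $\one$ is a summand of $f_*\one$.
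\item[(D4)] Over a field, $f_*M\boxtimes g_*N\cong(f\times g)_*(M\boxtimes N)$.
\item[(D5)] For a perfect field $F$, the thick subcategory generated by the $h(Y)$ with $Y$ smooth projective is $\D(F)$. Hence all objects of $\D(F)$ are dualizable, and every object of $\D(X)$ is dualizable on a dense open subset.
\end{enumerate}

For a morphism of varieties $X\to S$, we use universal local acyclicity (ULA) in the sense of Lu--Zheng \cite{LZ}. Its formal properties are in \cite[Ch.~3]{Pr} and \cite[\S\S4.4--4.5]{HM}. Fact (U3) for motives is \cite[Proposition~3.2.21]{Pr}, and it passes to $\D(X)$ by (D2).
\begin{enumerate}
\item[(U1)] Being ULA over $S$ is Zariski local on $X$ and stable under base change. The ULA objects form a thick subcategory. If $X=S$, they are the dualizable objects.
\item[(U2)] Smooth pullback and proper pushforward over $S$ preserve ULA objects. Pushforward along a closed immersion also detects them. If $S\to S'$ is smooth, an object that is ULA over $S$ is ULA over $S'$.
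\item[(U3)] Every object of $\D(X)$ is ULA over a dense open subset of $S$.
\item[(U4)] Let $S$ be smooth, let $j\colon U\to X$ be open, and let $M\in\D(U)$. If $j_!\mathbb DM$ is ULA over $S$, then the formation of $j_*M$ commutes with restriction to the fibers over points of $S$.
\end{enumerate}
Here (U4) holds because $j_*M$ is a shift of the relative dual of $j_!\mathbb DM$, and the relative dual of a ULA object commutes with base change.

We record two elementary lemmas.

\begin{lemma}\label{lem:constant}
Let $X$ be a connected variety and $a\in H^0_E(X)$. Then $x^*a\in K$ does not depend on $x\in X$. In particular, the stalks of a dualizable object have constant Euler characteristic.
\end{lemma}
\begin{proof}
Joining points by curves, we may assume that $X$ is a smooth curve. By the Gysin sequence, we may assume that it is projective. For two points $x,y$, an exterior power of the cycle $x-y$ is rationally trivial \cite{Vo}. The K\"unneth formula then gives $x^*=y^*$. For the last claim, let $a$ be the trace of the identity.
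\end{proof}

Consider a stable symmetric monoidal category with a t-structure such that $\one$ lies in the heart and the objects $\le0$ are closed under $\otimes$. An object $G$ of the heart is \emph{flat} if $G\otimes-$ preserves the heart.

\begin{lemma}\label{lem:flat}
Let $C$ be dualizable. If $C$ and $C^\vee$ are bounded with flat cohomology objects, then $\cH^i(C)$ is dualizable with dual $\cH^{-i}(C^\vee)$.
\end{lemma}
\begin{proof}
For bounded objects with flat cohomology, the K\"unneth map
\[ \bigoplus_{a+b=i}\cH^a(C_1)\otimes\cH^b(C_2)\to\cH^i(C_1\otimes C_2) \]
is an isomorphism. Thus these objects are closed under $\otimes$, and on them $\cH^\bullet$ is a monoidal functor to graded objects. Apply it to the duality data of $C$ and separate the degrees.
\end{proof}

\section{Generic Theory}\label{sec:generic}

In this section, $E$ has the affine Lefschetz property. We define a t-structure on the large category $\Dh(F)$ of a field, where existence is formal. We then prove that it restricts to $\D(F)$ when $F$ is the perfect closure of a rational function field. The main step is that the unit object is simple.

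\subsection{The Affine t-Structure}

Let $F\supseteq k$ be a perfect field. A \emph{generator} is an object $h(V)[n]$, where $V$ is a smooth affine $F$-scheme of pure dimension $n$. Let $\Dh(F)^{\le0}$ be the closure of the generators under colimits and extensions. By \cite[Proposition~1.4.4.11]{Lu}, it defines a t-structure. We write $M\le a$ for $M[a]\in\Dh(F)^{\le0}$. The objects $\le0$ are stable under tensor products and field extensions. As the generators are compact, a compact object $\le0$ is a summand of a finite extension of objects $Q[m]$, with $Q$ a generator and $m\ge0$ \cite[Appendix~A]{KN}.

Let $F_d$ be the perfect closure of $k(t_1,\dots,t_d)$. By (D3), $\D(F_d)$ is the colimit of the $\D(U)$ over dense open $U\subseteq\A^d$. Thus objects and morphisms of $\D(F_d)$ have models over some $U$, and have stalks at general points. A generator has a model $g_*\one[n]$, where $g$ is a composite
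\begin{equation}\label{eq:model}
V\to U'\to U.
\end{equation}
Here all three schemes are smooth and affine, the first map is smooth of relative dimension $n$, and the second is a finite universal homeomorphism.

\begin{lemma}\label{lem:basic}
Let $M\in\D(F_d)$ satisfy $M\le0$.
\begin{enumerate}
\item For general $x$, the stalk $M_x$ lies in degrees $\le0$.
\item For all sufficiently small affine $U$, we have $H^i(U,M)=0$ for $i>d$.
\end{enumerate}
Moreover, if $T\in\Dh(F_d)$ satisfies $T\le a$ for all $a$, then $T=0$.
\end{lemma}
\begin{proof}
We may assume that $M$ is a generator with model \eqref{eq:model}. After shrinking $U$, the object $g_!\one$ is dualizable. By duality, $g_*\one$ then commutes with base change. The affine Lefschetz property for the fibers of $V\to U'$ gives (1), and the same property for $V$ gives (2).

By (2), the functor $R\Hom(\one,-)$ sends $\Dh(F_d)^{\le0}$ to complexes in degrees $\le d$. Every compact $P$ is dualizable, and $P^\vee$ is bounded above by (D5) and Mayer--Vietoris. Hence $R\Hom(P,T)=R\Hom(\one,P^\vee\otimes T)=0$, so $T=0$.
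\end{proof}

The proof of the next proposition is postponed to Section~\ref{sec:stalk}.

\begin{proposition}[Stalk Estimate]\label{prop:stalk}
Let $V$ be a smooth affine $F$-scheme of dimension $n$, and let $c\colon V\to\A^1_F$ be any morphism. Then the stalk at the origin satisfies $(c_*\one)_0\le n$.
\end{proposition}

\subsection{Simplicity of the Unit}

The following lemma lets us compute a tensor square on the affine line.

\begin{lemma}\label{lem:square}
Let $f\in F[x]$ be nonconstant, and let $N\in\D(\A^1_F)$ vanish on $f^{-1}(0)$. Suppose that, near $\infty\in\PP^1_F$, the object $N$ extends to a dualizable object across $\infty$. Define $b\colon\A^2_F\to\A^1_F$ by $b(x_1,x_2)=f(x_1)f(x_2)$. Then
\[ \bigl(b_*(N\boxtimes N)\bigr)_0=0. \]
\end{lemma}
\begin{proof}
For $B\in\D(\A^1_F)$ and a function $\varphi$, write $B(\varphi)$ for $\varphi^*B$. Let $J$ denote the inclusion of $\{v\ne0\}$ in the plane with coordinates $(v,t)$. We first prove, for every $e\ge1$, that
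\begin{equation}\label{eq:local}
B_0=0\quad\Longrightarrow\quad\bigl(J_*B(tv^e)\bigr)_{(0,0)}=0.
\end{equation}
By (D3), we may pull back along $t=\tau^e$ and replace $B$ by its pullback under the $e$-th power map. So assume $e=1$.

Blow up the origin of the plane with coordinates $(v,z)$. The two charts have coordinates $(v,t)$ with $z=tv$, and $(\sigma,z)$ with $v=\sigma z$. Let $C$ be the exceptional curve, and let $A$ be the pushforward of $B(z)$ from $\{v\ne0\}$ to the blowup. Write $j\colon\Gm\to\A^1$. Proper base change and (D4) give
\[ \RG(C,A|_C)\cong(j_*\one)_0\otimes B_0=0. \]
On the second chart, $A=j_*\one\boxtimes j_*j^*B$. Its restriction to $\{z=0\}$ has no compactly supported cohomology, because $\RG_c(\A^1,j_*\one)$ is dual to a shift of $\RG(\A^1,j_!\one)=0$. The one remaining point of $C$ is the origin of the first chart. The stalk of $A$ there must therefore vanish, which proves \eqref{eq:local}.

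Now take $B=f_*N$. Then $B_0=0$ and $b_*(N\boxtimes N)=m_*(B\boxtimes B)$, where $m(a_1,a_2)=a_1a_2$. Compactify $m$ by the closure of $\{a_1a_2=t\}$ in $\PP^1\times\PP^1\times\A^1$. This adds two points to the fiber over $0$, and $B\boxtimes B$ vanishes on the rest of that fiber. By proper base change and symmetry, it suffices to treat one added point. Near it, the coordinates are $w=1/a_1$ and $t$. We must show that the pushforward of $B(1/w)\otimes B(tw)$ from $\{w\ne0\}$ has zero stalk at $(0,0)$.

Put $v=1/x$ and $e=\deg f$, so that $1/f(x)=v^eu(v)$ with $u(0)\ne0$. By the projection formula for $f$, the stalk in question is that of
\[ J_*\bigl(N(1/v)\otimes B(tu(v)v^e)\bigr) \]
at $(0,0)$. The first factor extends to a dualizable object across $v=0$, so it can be moved outside $J_*$. Replacing the coordinate $t$ by $tu(v)$, we conclude by \eqref{eq:local}.
\end{proof}

\begin{proposition}\label{prop:simple}
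The unit $\one$ is a simple object of the heart of $\Dh(F_d)$.
\end{proposition}
\begin{proof}
For $d=0$, the affine Lefschetz property says that the t-structure is the usual one on complexes of $K$-vector spaces. Let $d>0$, put $F'=F_{d-1}$ and $F=F_d$, and assume the result for $F'$. The unit is nonzero and is itself a generator. Every nonzero object of the heart receives a nonzero map from a generator. It therefore suffices to prove the following for a generator $Q_F$ and a nonzero map $\mu\colon Q_F\to\one[-i]$ with $i\ge0$: we have $i=0$, and $\cH^0(\mu)$ is an epimorphism.

\smallskip\noindent\emph{Step 1.}
Spread out over an affine open $j\colon U\hookrightarrow\PP^1_{F'}$ with complement $S$. As in \eqref{eq:model}, we get $Q=g_*\one[n]$ on $U$, where $g\colon V\to U$ and $V$ is smooth affine of dimension $n+1$ over $F'$. We may assume that $Q$ is dualizable and that $\mu$ is defined on $U$.

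We have $\RG(U,Q)=h(V)[n]\le1$. Choose a coordinate on $\PP^1_{F'}$ with $\infty\in U$, and a polynomial with zero set $S$. Compose this polynomial with $g$ over $U\setminus\{\infty\}$. Proposition~\ref{prop:stalk} then gives $\RG(S,(j_*Q)|_S)\le1$. By localization,
\[ P\coloneqq\RG_c(U,Q)[2]\le0. \]
The map $\mu$ is adjoint to a nonzero map $\nu\colon P\to\one[-i]$ over $F'$. By induction, $i=0$ and $\cone(\nu)\le-1$. The same bound holds for $\nu_F$.

\smallskip\noindent\emph{Step 2.}
Let $\delta\in U(F)$ be the tautological point, and let $\gamma\colon Q_F\to P_F$ be the restriction to $\delta$ of the adjunction unit. Then $\mu=\nu_F\circ\gamma$. After extending scalars to $F$, purity identifies $\gamma$ with the Gysin map of the rational point $\delta$ of $U_F$. Choose a new coordinate on $\PP^1_F$ with $\delta=\infty$. Let $N$ be the restriction of $j_!Q$ to $\A^1_F=\PP^1_F\setminus\{\delta\}$. The Gysin triangle gives
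\[ R\coloneqq\cone(\gamma)\cong\RG(\A^1_F,N)[2]. \]
As a cone of objects $\le0$, it satisfies $R\le0$. Since $\cH^0(\nu_F)$ is an epimorphism, the cokernel $G$ of $\cH^0(\mu)$ is a quotient of $\cH^0(R)$.

\smallskip\noindent\emph{Step 3.}
We show that $R\otimes R\le-1$. Let $f\in F[x]$ have zero set $S_F$. Lemma~\ref{lem:square} applies, because $Q$ is dualizable at $\delta$. Let $V'\subseteq V\otimes_{F'}F$ be the preimage of $U_F\setminus\{\delta\}$, and put
\[ c\coloneqq b\circ(g\times g)\colon V'\times V'\to\A^1_F. \]
This map lands in $\Gm$, and $c_*\one[2n]$ agrees with $b_*(N\boxtimes N)$ there. By the lemma, $b_*(N\boxtimes N)$ is the extension by zero of this common restriction. Using (D4), we obtain
\[ R\otimes R\cong\fib\bigl(h(V'\times V')\to(c_*\one)_0\bigr)[2n+4]. \]
The scheme $V'\times V'$ is smooth affine of dimension $2n+2$. By Proposition~\ref{prop:stalk}, both terms are $\le2n+2$. The fiber is thus $\le2n+3$, as claimed.

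\smallskip\noindent\emph{Step 4.}
By Steps 2 and 3, $\cH^0(G\otimes G)=0$. Write $G=\one/I$. The map $\cH^0(I\otimes G)\to G$ is zero, because its composite with the epimorphism $I\to\cH^0(I\otimes G)$ is $I\to\one\to G$. Its cokernel is $\cH^0(G\otimes G)$. Hence $G=0$.
\end{proof}

\subsection{Cells}

An object $P\in\D(F_d)$ is a \emph{cell} if $P\le0$ and $P^\vee\le0$. Cells are closed under tensor products, duals, summands, and extensions. For a cell $P$, the functor $P\otimes-$ and its left adjoint are right t-exact, so it is t-exact. In particular, $P$ lies in the heart. By Lemmas~\ref{lem:basic} and~\ref{lem:constant}, its general stalks lie in degree $0$ and have constant dimension.

\begin{lemma}\label{lem:faithful}
A nonzero map of cells is nonzero on general stalks.
\end{lemma}
\begin{proof}
By duality, we may assume that the target is $\one$. The cone is then $\le-1$ by Proposition~\ref{prop:simple}. By Lemma~\ref{lem:basic}(1), the map is surjective on general stalks.
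\end{proof}

\begin{lemma}\label{lem:kernels}
The kernel and the cokernel of a map of cells $\phi\colon P\to Q$ are cells.
\end{lemma}
\begin{proof}
Assume $\phi\ne0$. By Lemma~\ref{lem:faithful}, there is a largest $r$ with $\bigwedge^r\phi\ne0$, and $\phi$ has rank $r$ on general stalks. Put $N=\bigwedge^rP\otimes\bigwedge^rQ^\vee$. We define $\mu\colon N\to\one$ and $\psi\colon N\otimes Q\to P$ by minors and adjugates. For $\omega=p_1\wedge\dots\wedge p_r\otimes q_1\wedge\dots\wedge q_r$ and $A=(q_a(\phi p_b))_{a,b}$, the formulas are
\[ \mu(\omega)=\det A,\qquad \psi(\omega\otimes v)=\sum_{a,b}p_b\,\operatorname{adj}(A)_{ba}\,q_a(v). \]
They involve only $\phi$, permutations, and evaluations, so they define maps of cells. The map $\mu$ is nonzero, hence an epimorphism. The vanishing of the minors of size $r+1$ gives
\[ \phi\circ\psi\circ(1_N\otimes\phi)=\mu\otimes\phi \]
on general stalks, and hence in $\D(F_d)$ by Lemma~\ref{lem:faithful}.

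Let $G$ be the cokernel of $\phi$. By this identity, $\mu\otimes1_Q-\phi\psi$ induces a map $N\otimes G\to Q$. Its composite with $Q\to G$ is $\mu\otimes1_G$. Let $M$ lie in the heart, and let $i<0$. The epimorphism
\[ \mu\otimes1\colon N\otimes\cH^i(G\otimes M)\to\cH^i(G\otimes M) \]
then factors through $\cH^i(Q\otimes M)=0$. By the last assertion of Lemma~\ref{lem:basic}, $G\otimes M$ lies in the heart. Thus $G$ is flat.

The kernel of an epimorphism between flat objects is flat, so the image and the kernel of $\phi$ are flat. The same holds for $\phi^\vee$. Lemma~\ref{lem:flat}, applied to $\cone(\phi)$, shows that the kernel and the cokernel are dualizable with duals in the heart. Since $\one$ is compact, they are compact. Hence they are cells.
\end{proof}

\begin{theorem}\label{thm:generic}
The t-structure on $\Dh(F_d)$ restricts to a bounded t-structure on $\D(F_d)$, whose heart consists of the cells. An object is $\le0$ (resp.\ $\ge0$) if and only if its general stalks are.
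\end{theorem}
\begin{proof}
By Lemma~\ref{lem:kernels}, the bounded objects whose cohomology objects are cells form a thick subcategory. We show by induction on $n$ that it contains $h(Y)$ for $Y$ smooth projective of pure dimension $n$. Choose smooth hyperplane sections $H$ and $H'$ meeting transversally, and put
\[ P(H,H')\coloneqq\fib\bigl(h(Y\setminus H)\to h(H'\setminus H)\bigr)[n]. \]
This is an extension of two generators. It is the cohomology of the object on $Y$ obtained from $\one[n]$ on $Y\setminus(H\cup H')$ by $*$-extension across $H$ and $!$-extension across $H'$. By transversality and purity, the two extensions commute. Verdier duality therefore gives $P(H,H')^\vee\cong P(H',H)$, so $P(H,H')$ is a cell. By the Gysin triangles, $h(Y)$ is built from this cell, $h(H)$, $h(H')$, and $h(H\cap H')$. This completes the induction, and (D5) gives the first claim. The second follows because the general stalks of a nonzero cell are nonzero and lie in degree $0$.
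\end{proof}

\subsection{The Stalk Estimate}\label{sec:stalk}

We now prove Proposition~\ref{prop:stalk}. Let $i$ be the inclusion of the origin in $\A\coloneqq\A^1_F$, and let $j$ be the inclusion of its complement. We work in $\DM$ and keep track of Tate twists. By \cite[Theorem~16.1.4]{CD2}, $\DM(\A)$ is the stabilization of Voevodsky's category $\DM^{\mathrm{eff}}(\A)$ of rational motives with transfers.

\subsubsection*{Step 1}
We construct a functor $\Theta\colon\DM(\A)\to\DM(F)$. Let $T$ be a smooth affine $F$-scheme. Consider the affine \'etale maps $T'\to T\times\A$ that are isomorphisms over $T\times\{0\}$. They form a pro-object $T^h$, functorial in $T$, whose limit is the henselization along $T\times\{0\}$. Put $M\langle T\rangle\coloneqq\colim_{T'}\RG(T',M)\in\DM(F)$, and
\[ \Theta(M)\coloneqq\colim_m\ \colim_{[r]\in\Delta^{\mathrm{op}}}\ M(m)[m]\bigl\langle\Delta^r\times\Gm^{\wedge m}\bigr\rangle. \]
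Here $\Delta^r$ is the algebraic simplex, and $\Gm^{\wedge m}$ indicates the reduced summand of the value on $\Gm^m$. The transition maps come from the identification of $\Gm^{\wedge1}$ with $\Q(1)[1]$ and from the maps $(T\times\Gm)^h\to T^h\times\Gm$.

The functor $\Theta$ preserves colimits and commutes with tensoring by dualizable objects of $\DM(F)$. Since the zero fiber of $T'$ is $T$, homotopy invariance gives $\Theta i_*\cong\mathrm{id}$.

\subsubsection*{Step 2}
For a presheaf with transfers $P$ on smooth $\A$-schemes, put $P^h(T)\coloneqq\colim_{T'}P(T')$. For a complex of such presheaves, put
\[ \theta_m(P)\coloneqq(C_*P^h)(\Gm^{\wedge m}), \]
where $C_*$ is the Suslin complex. We show that the colimit-preserving functor $\theta_m$ factors through $\DM^{\mathrm{eff}}(\A)$.

First, $P^h$ has transfers. Indeed, a scheme finite over $T_1^h$ is henselian along its zero fiber. So any $\A$-morphism from it to $T_2\times\A$ lifts uniquely to each $T_2'$. Hence finite correspondences from $T_1^h$ to $T_2'$ are the same as those to $T_2\times\A$, and $T\mapsto T^h$ is functorial for finite correspondences. We extend $P^h$ to nonaffine smooth schemes by left Kan extension, which does not change its affine values.

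Next, suppose that $P$ is Nisnevich locally zero. Let $\sigma\in P(T')$, and let $x$ be any scheme point of $T$. Then $\sigma$ vanishes on an affine Nisnevich neighborhood $T''$ of $(x,0)$. If $T_1$ is the zero fiber of $T''$, the map $T_1^h\to T'$ lifts to $T''$. So $\sigma$ vanishes in $P^h(T_1)$, and $P^h$ is locally zero.

By \cite[Theorem~13.12]{MVW}, the homology presheaves of $C_*P^h$ are then locally zero. They are homotopy invariant with transfers, so their contractions are locally zero as well \cite[Proposition~23.5]{MVW}. Evaluating on $\Spec F$ gives $\theta_m(P)=0$. It follows that $\theta_m$ kills every locally acyclic complex: use the spectral sequence for complexes bounded above, and pass to a colimit of truncations.

Finally, an $\A^1$-homotopy between maps of presheaves induces one after applying $(-)^h$. Hence $\theta_m$ inverts the maps $\Q_{\mathrm{tr}}(Y\times\A^1)\to\Q_{\mathrm{tr}}(Y)$. This gives the factorization.

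\subsubsection*{Step 3}
We show that $\Theta j_!=0$. Since $\DM(F)$ is generated by dualizable objects, it suffices by Step 1 to prove $R\Hom(\Q,\Theta(M))=0$ when $M$ is a twist $M(Y)(-s)[-s]$ of the motive of a smooth scheme $Y$ over $\A\setminus\{0\}$.

Let $M_m\in\DM^{\mathrm{eff}}(\A)$ be the $m$-th level of the $\Gm$-spectrum $M$, and let $\Omega$ denote $\Gm$-loops. Then
\[ R\Hom(\Q,\Theta(M))=\colim_m\theta_m(M_m). \]
The transition maps are given by $M_m=\Omega^aM_{m+a}$ and the natural transformations $\theta_m\Omega^a\to\theta_{m+a}$. For $m\ge s$, let $P_m$ be the motivic localization of $\Q_{\mathrm{tr}}(Y\times\Gm^{\wedge(m-s)})$. A connected smooth $\A$-scheme with nonempty zero fiber has no nonzero finite correspondence to a scheme over $\A\setminus\{0\}$. Hence $\theta_m(P_m)=0$ by Step 2.

We have $M_m=\colim_a\Omega^aP_{m+a}$. So every cohomology class of $\theta_m(M_m)$ comes from some $\theta_m(\Omega^aP_{m+a})$. By naturality, its image in $\theta_{m+a}(M_{m+a})$ comes from $\theta_{m+a}(P_{m+a})=0$. Thus the colimit vanishes.

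\subsubsection*{Step 4}
By localization, Steps 1 and 3 give $\Theta\cong i^*$. Take $M=c_*\Q[n]$ and $T=\Delta^r\times\Gm^m$. By smooth base change,
\[ \mathcal E\otimes\RG(T',M(m)[m])\cong h(V\times_\A T')[n+m]. \]
The scheme $V\times_\A T'$ is smooth and affine of dimension at most $n+r+m$, so this object is $\le r$. The $r$-th graded piece of the skeletal filtration of a geometric realization is a summand of the $r$-th term shifted by $[r]$. Therefore $\mathcal E\otimes\Theta(M)\le0$, which is Proposition~\ref{prop:stalk}. \qed

\section{Constructible Theory}\label{sec:constructible}

We now pass from function fields to varieties, and then define the fundamental groupoid. For a variety $X$ and $M\in\D(X)$, the notation $M\le a$ or $M\ge a$ refers to the stalks at all points of $X$.

\subsection{The Stalkwise t-Structure}

In this subsection, $E$ has the affine Lefschetz property.

\begin{lemma}\label{lem:dense}
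Let $X$ be an irreducible variety of dimension $d$, and let $M,N\in\D(X)$.
\begin{enumerate}
\item If $M\le0$ and $N\ge1$, then every map $M\to N$ vanishes on a dense open subset.
\item On a dense open subset, the stalks of $M$ are uniformly bounded, and there is a triangle $M'\to M\to M''$ with $M'\le0$ and $M''\ge1$.
\item If $M\le0$, there are arbitrarily small dense open $U$ with $H^i(U,M)=0$ for $i>d$.
\end{enumerate}
\end{lemma}
\begin{proof}
For open subsets of $\A^d$, this is Theorem~\ref{thm:generic} and Lemma~\ref{lem:basic}. In general, after shrinking $X$, there is a finite \'etale map $f$ onto such a subset. The stalks of $f_*M$ are sums of stalks of $M$, and $M$ is a summand of $f^*f_*M$. This gives (3). It also gives (1), since $\Hom(f^*f_*M,N)=\Hom(f_*M,f_*N)$.

For (2), the object $f^*f_*M$ has such a triangle at the generic point. By (1), the projector onto $M$ lifts uniquely to the first term of that triangle, and the lift is idempotent. Splitting it gives the triangle for $M$.
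\end{proof}

\begin{theorem}\label{thm:tstructure}
For every variety $X$, the objects $\le0$ and the objects $\ge0$ form a bounded t-structure on $\D(X)$. In particular, an object with zero stalks is zero.
\end{theorem}
\begin{proof}
We prove the theorem together with the following assertion, by induction on $d=\dim X$.
\begin{itemize}
\item[$(*)$] If $j\colon U\to X$ is an immersion and $N\ge0$, then $j_*N\ge0$.
\end{itemize}
Both are clear for $d=0$. Let $d>0$.

\smallskip\noindent\emph{Step 1. Reduction of $(*)$.}
The assertion is local on $X$, so we may take $X$ affine, and then projective. We may also shrink $U$. Indeed, let $u\colon U'\to U$ be dense open with complement $z$, and suppose that $(ju)_*u^*N\ge0$. Then $u_*u^*N\ge0$, so $z^!N=\fib(z^*N\to z^*u_*u^*N)\ge0$. By induction, $(jz)_*z^!N\ge0$. Thus $j_*N$ is an extension of objects $\ge0$.

Treating components separately, we may now assume that $X$ is irreducible, that $U$ is smooth and dense, and that $N$ is dualizable. By Lemma~\ref{lem:dense}(3), we may also assume that $H^i(U,N^\vee)=0$ for $i>d$. By duality, $H^i_c(U,N)=0$ for $i\le0$.

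We also have $H^i(U,N)=0$ for $i<0$. By Lemma~\ref{lem:dense}(1), any such class is supported on a proper closed subset. Stratify this subset by smooth varieties $Y$, of codimension $c_Y$ in $U$. By purity, cohomology with this support is built from the groups $H^{i-2c_Y}(Y,N|_Y)$, and these vanish by the theorem in lower dimension.

\smallskip\noindent\emph{Step 2. Proof of $(*)$.}
Put $Z=X\setminus U$ and $A=(j_*N)|_Z$. By induction, $\D(Z)$ has the stalkwise t-structure. The universal hyperplane section of $X$ is smooth over $X$. Applying (U3) and (U4) to it, we find that $j_*N$ commutes with restriction to a general hyperplane. By induction, $\tau^{<0}A$ has zero stalks on such a hyperplane. All but finitely many points lie on one, because a proper closed subset of the dual projective space contains only finitely many hyperplanes. So $\tau^{<0}A$ has finite support.

For $i<0$, Step 1 and the exact sequence
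\[ H^i(U,N)\to H^i(Z,A)\to H^{i+1}_c(U,N) \]
give $H^i(Z,\tau^{<0}A)=H^i(Z,A)=0$. Hence $\tau^{<0}A=0$, which proves $(*)$.

\smallskip\noindent\emph{Step 3. The t-structure.}
Let $\phi\colon M\to N$ with $M\le0$ and $N\ge1$. By Lemma~\ref{lem:dense}, $\phi$ vanishes on a dense open $j\colon U\to X$, with complement $z$. So it comes from a map $z^*M\to z^!N$. We have $z^!N\ge1$ by $(*)$, so this map is zero by induction.

Given any $M$, choose $U$ with a triangle $M'\to j^*M\to M''$ as in Lemma~\ref{lem:dense}(2). Put
\[ M_1=\fib(M\to j_*M''),\qquad M_2=\fib(M_1\to z_*\tau^{\ge1}z^*M_1). \]
Then $M_2\le0$. The cone of $M_2\to M$ is an extension of $j_*M''$ and $z_*\tau^{\ge1}z^*M_1$, so it is $\ge1$ by $(*)$. Boundedness follows from Lemma~\ref{lem:dense}(2) and induction.
\end{proof}

\subsection{Fundamental Groupoids}

From here to the end of Section~\ref{sec:kpi1}, we assume only the conclusion of Theorem~\ref{thm:tstructure}. Pullbacks, tensor products, and finite pushforwards are then t-exact, and every $f_*$ is left t-exact. The stalk functors are exact and jointly faithful on the heart.

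\begin{definition}
An \emph{$E$-local system} on $X$ is a dualizable object of $\D(X)$ that lies in the heart. We denote their category by $\Loc(X)$.
\end{definition}

\begin{proposition}\label{prop:tannakian}
The cohomology objects of a dualizable object are local systems. The category $\Loc(X)$ is closed under kernels, cokernels, and extensions in the heart. If $X$ is connected, then $\Loc(X)$ is Tannakian over $K$, and every stalk functor is a fiber functor.
\end{proposition}
\begin{proof}
All objects of the heart are flat, so the first claim is Lemma~\ref{lem:flat}. The second follows by taking cones. Thus $\Loc(X)$ is a rigid abelian tensor category. If $X$ is connected, then $\End(\one)=K$ by Lemma~\ref{lem:constant}. Hence $\one$ is simple, and the exact tensor functors $x^*$ are faithful \cite[Propositions~1.17 and~1.19]{DeM}.
\end{proof}

\begin{definition}
The \emph{fundamental groupoid} $\Pi_1^E(X)$ has the points of $X$ as objects. The morphisms from $x$ to $y$ form the affine $K$-scheme of tensor isomorphisms $x^*\to y^*$ on $\Loc(X)$.
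\end{definition}

By Tannaka duality, $\Rep(\Pi_1^E(X))=\Ind\Loc(X)$, and the invariants functor is $\Hom(\one,-)$. Its derived functors are written $H^i(\Pi_1^E(X),-)$. Local systems are compact and have no negative extensions. Hence $\Ind\Loc(X)$ is a full subcategory of $\Dh(X)$, and $H^\bullet(X,-)$ is a $\delta$-functor on it that commutes with filtered colimits.

\section{\texorpdfstring{$K(\pi,1)$}{K(pi,1)} Varieties}\label{sec:kpi1}

The aim of this section is to kill cohomology classes by enlarging local systems. In characteristic $0$, the classical tool is an Artin neighborhood. In characteristic $p$, wild ramification can jump along the fibers of such a neighborhood. We use families of general cubic curves instead.

\subsection{Non-Characteristic Curves}

The next two lemmas are Beilinson's \cite{Be2} in the case of \'etale sheaves. We reproduce his arguments to show that they need only (U1)--(U3).

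Let $\PP=\PP^n$, let $\PP^\vee$ be its dual, and let $I\subseteq\PP\times\PP^\vee$ be the incidence variety, with projections $p$ and $q$. Then $I$ is the projectivized cotangent bundle of both $\PP$ and $\PP^\vee$. For $M\in\D(\PP)$, let $\Sigma(M)\subseteq I$ be the complement of the largest open subset on which $p^*M$ is ULA over $\PP^\vee$. Define $\Sigma(G)\subseteq I$ for $G\in\D(\PP^\vee)$ symmetrically.

Let $g\colon T\to S$ be a smooth morphism of varieties, let $\gamma\colon T\to\PP$ be any morphism, and let $\Sigma\subseteq I$ be closed. A point $u\in T$ is \emph{$\Sigma$-characteristic} if some covector at $\gamma(u)$ with class in $\Sigma$ vanishes on $d\gamma(\ker dg_u)$. This is a closed condition on $u$.

\begin{lemma}\label{lem:microlocal}
The object $\gamma^*M$ is ULA over $S$ away from the $\Sigma(M)$-characteristic points.
\end{lemma}
\begin{proof}
We first show that, for $G\in\D(\PP^\vee)$, the object $\gamma^*p_*q^*G$ is ULA away from the $\Sigma(G)$-characteristic points. Remove these points from $T$. By proper base change and (U2), it suffices to show that the pullback of $G$ to $T\times_\PP I$ is ULA over $S$ near each point $(u,H)$. If $(\gamma(u),H)\notin\Sigma(G)$, it is ULA over $T$ there, hence over $S$. Otherwise, the equation of $H$ has nonzero differential along the fiber of $g$ at $u$. Then $T\times_\PP I\to S\times\PP^\vee$ is smooth at $(u,H)$, and the claim follows because $G$ is ULA over $k$.

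Now take $G=q_*p^*M$. The map $I\times_{\PP^\vee}I\to\PP\times\PP$ has fiber $\PP^{n-1}$ over the diagonal and $\PP^{n-2}$ elsewhere. The powers of the hyperplane class therefore give a triangle
\[ C\to p_*q^*G\to M[2-2n] \]
with $C$ constant. So $\gamma^*M$ is ULA away from the $\Sigma(G)$-characteristic points.

It remains to see that $\Sigma(G)\subseteq\Sigma(M)$. Apply the first paragraph with $\PP$ and $\PP^\vee$ exchanged, to the object $M$ and the pair $(g,\gamma)=(p,q)$. The $\Sigma(M)$-characteristic points of this pair are exactly the points of $\Sigma(M)$. Hence $q^*G$ is ULA over $\PP$ outside $\Sigma(M)$.
\end{proof}

\begin{lemma}\label{lem:dimension}
We have $\dim\Sigma(M)\le n-1$.
\end{lemma}
\begin{proof}
Let $\iota\colon\PP\to\PP'$ be the cubic Veronese embedding. Let $\xi'$ be a covector at $\iota(z)$ with $\xi=\iota^*\xi'\ne0$. We claim that $[\xi]\in\Sigma(M)$ implies $[\xi']\in\Sigma(\iota_*M)$.

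In suitable polynomial coordinates on an affine chart $O\ni\iota(z)$, the map $\iota$ is a linear inclusion. So there is a smooth retraction $r\colon O\to\iota^{-1}(O)$ with $r^*\xi=\xi'$. Put $T=O\times_\PP I$, with its maps $\gamma\colon T\to\PP'$ and $g\colon T\to\PP^\vee$. At $u=(\iota(z),[\xi])$, we have $d\gamma(\ker dg_u)=\ker\xi'$. If $[\xi']\notin\Sigma(\iota_*M)$, then $\gamma^*\iota_*M$ is ULA near $u$ by Lemma~\ref{lem:microlocal}. This object is locally the pushforward of $p^*M$ along a closed immersion. So $[\xi]\notin\Sigma(M)$ by (U2), which proves the claim.

Suppose that $\Sigma(M)$ contains an irreducible $\Sigma_0$ of dimension $n$. Let $W$ be the space of cubic forms, and put
\[ Y=\{((z,[\xi]),s)\in\Sigma_0\times W\mid s(z)=0,\ ds(z)\in k^\times\xi\}. \]
Cubic forms realize arbitrary first jets at any two distinct points. Hence $Y$ is irreducible of dimension $\dim W$, and $\dim(Y\times_WY)\le\dim W$. So $Y\to W$ is generically finite and dominant. By the claim, $\Sigma(\iota_*M)$ dominates the dual of $\PP'$. This contradicts (U3).
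\end{proof}

\begin{corollary}\label{cor:curves}
For $M\in\D(\A^n)$, there is a closed conical subset $B$ of the tangent bundle of $\A^n$, of dimension at most $2n-2$, with the following property. For every $\gamma\colon S\times\A^1\to\A^n$, the object $\gamma^*M$ is ULA over $S$ near each point $(y,t)$ at which $(\gamma,\partial_t\gamma)\notin B$.
\end{corollary}
\begin{proof}
Extend $M$ by zero to $\PP^n$, and let $B$ be the union of the kernels of the covectors in $\Sigma(M)$.
\end{proof}

\begin{corollary}\label{cor:infinity}
Let $M\in\D(\A^n\times\A^1)$. For general $(a,b)\in\A^n\times\A^n$, the following holds for all morphisms $c,e\colon S\to\A^n$. The pullback of $M$ under
\[ S\times\A^1\to\A^n\times\A^1,\qquad(y,t)\mapsto\bigl(at^3+bt^2+c(y)t+e(y),\,t\bigr), \]
extended by zero to $S\times\PP^1$, is ULA over $S$ near $S\times\{\infty\}$.
\end{corollary}
\begin{proof}
Pull $M$ back under $(w,s)\mapsto(w/s^3,1/s)$ and extend it by zero across $s=0$. Corollary~\ref{cor:curves} on $\A^{n+1}$ gives a cone $B$ of dimension at most $2n$. In these coordinates, the curves are
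\[ s\mapsto\bigl(a+bs+c(y)s^2+e(y)s^3,\,s\bigr). \]
At $s=0$, they have position $(a,0)$ and velocity $(b,1)$, independently of $y$. The multiples of these tangent vectors sweep out a set of dimension $2n+1$. So the general one lies outside $B$.
\end{proof}

\subsection{Artin Vanishing}

The next theorem completes the proof of Theorem~\ref{intro:tstructure}.

\begin{theorem}\label{thm:artin}
Assume that the stalkwise t-structures exist. If $X$ is an affine variety and $M\le0$, then $H^i(X,M)=0$ for $i>\dim X$.
\end{theorem}
\begin{proof}
By Noether normalization, we may assume that $X=\A^n$ with $n\ge1$.

Let $n=1$. By d\'evissage, we may assume that $M=j_!L$, where $j\colon U\to\A^1$ is dense open and $L\in\Loc(U)$. Let $J\colon U\to\PP^1$ be the inclusion. Then $H^i(\A^1,j_!L)$ is dual to the cohomology in degree $2-i$ of
\[ \fib\bigl(\RG(U,L^\vee)\to(J_*L^\vee)_\infty\bigr). \]
Both terms are $\ge0$, so we need only injectivity on $H^0$. A nonzero section $\one\to L^\vee$ is a monomorphism by Proposition~\ref{prop:tannakian}. Since $J_*$ is left t-exact, it induces an injection of $H^0((J_*\one)_\infty)=K$ into $H^0((J_*L^\vee)_\infty)$. So the section has nonzero image.

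Let $n>1$. Apply Corollary~\ref{cor:infinity} to $\mathbb DM$ on $\A^{n-1}\times\A^1$, with $S=\A^{n-1}$, $c=0$, and $e=\mathrm{id}$. The map in the corollary is then an automorphism, and we replace $M$ by its pullback. By (U4) and proper base change, the pushforward of $M$ to $\A^{n-1}$ commutes with taking stalks. It is thus $\le1$ by the case $n=1$, and we conclude by induction.
\end{proof}

\subsection{Effacement}

Let $L\in\Loc(X)$. A class $\alpha\in H^i(X,L)$ is \emph{effaceable} on an open $S\subseteq X$ if some monomorphism $L|_S\to L'$ in $\Loc(S)$ sends $\alpha|_S$ to zero.

\begin{lemma}\label{lem:efface}
Let $V\subseteq\A^n$ be open, let $x\in V$, and let $L\in\Loc(V)$. There is an open neighborhood $S$ of $x$ on which all classes in $H^i(V,L)$ with $i>0$ are effaceable. If $V=\A^n$, we may take $S=V$.
\end{lemma}
\begin{proof}
Join $y\in V$ to $x$ by the curve
\[ \gamma(y,t)=a(t^3-t)+b(t^2-t)+tx+(1-t)y, \]
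with $(a,b)$ general. Extend $L^\vee$ by zero to $\A^n$, pull it back by $\gamma$, and extend the result by zero to $V\times\PP^1$. We claim that this object is ULA over $V$ near $\{x\}\times\PP^1$.

Near $t=\infty$, this is Corollary~\ref{cor:infinity}. At points mapping into $V$, such as $t=0,1$, the object is locally dualizable. For $t\ne0,1,\infty$, the Wronskian of $t^3-t$ and $t^2-t$ is $\pm(t^2-t)^2\ne0$. So $(a,b)\mapsto(\gamma,\partial_t\gamma)(x,t)$ is an isomorphism. The triples $(a,b,t)$ for which this jet lies in the cone $B$ of Corollary~\ref{cor:curves} form a set of dimension at most $2n-1$. A general $(a,b)$ occurs in no such triple, and the claim follows. Since $\PP^1$ is proper, the object is ULA on $S\times\PP^1$ for some open $S\ni x$. If $V=\A^n$, the first two cases cover $V\times\PP^1$, and we take $S=V$.

Let $C\subseteq S\times\A^1$ be the preimage of $V$, with projection $\pi\colon C\to S$. By (U1) and (U2), $\pi_!\gamma^*L^\vee$ is dualizable. By duality, $R=\pi_*\gamma^*L$ is dualizable, with stalks $\RG(C_y,\gamma^*L)$. The sections $t=0$ and $t=1$ give maps
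\[ \rho_0\colon R\to L|_S,\qquad\rho_1\colon R\to L_x\otimes\one. \]
Put $R'=\fib(\rho_1)$. Each $C_y$ is a connected affine curve. By Proposition~\ref{prop:tannakian} and Theorem~\ref{thm:artin}, the stalks of $R'$ lie in degree $1$. Hence $L'=\cone(\rho_0\colon R'\to L|_S)$ fits into an exact sequence of local systems
\[ 0\to L|_S\to L'\to R'[1]\to0. \]
Let $\alpha\in H^i(V,L)$ with $i>0$. The class $\gamma^*\alpha\in H^i(S,R)$ is killed by $\rho_1$, because $x^*\alpha=0$. So it lifts to $H^i(S,R')$. Its image under $\rho_0$ is $\alpha|_S$, which therefore dies in $H^i(S,L')$.
\end{proof}

\begin{proposition}\label{prop:efface}
Let $X$ be smooth, let $L\in\Loc(X)$, and let $\alpha\in H^i(X,L)$ with $i>0$. Then $\alpha$ is effaceable on a neighborhood of each point. If $X$ is affine and $k$ has characteristic $p>0$, then $\alpha$ is effaceable on $X$.
\end{proposition}
\begin{proof}
Let $f\colon X\to V$ be finite \'etale. Suppose that $f_*L\hookrightarrow L'$ kills $\alpha\in H^i(V,f_*L)$. Then the pushout of $f^*f_*L\hookrightarrow f^*L'$ along the counit $f^*f_*L\to L$ kills $\alpha$. So effaceability passes to finite \'etale covers.

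Let $x\in X$. We may assume that $X$ is a dense open subset of an irreducible projective variety $\overline X$ of dimension $n\ge1$. By Bertini's theorem, there are forms $s_1,\dots,s_n$ of the same large degree whose common zeros on $\overline X$ form a finite reduced subscheme of $X$ containing $x$. Choose $s_0$ of that degree with no zero on this subscheme. The resulting finite map $\overline X\to\PP^n$ restricts to a finite \'etale map from a neighborhood of $x$ in $X$ onto an open subset of $\A^n$. Lemma~\ref{lem:efface} gives the first claim.

For the second, embed $X$ as a closed subvariety of $\A^N$. As $X$ is smooth and affine, it is a retract of an affine \'etale neighborhood $Y\to\A^N$ \cite[Tag~07M7]{St}. In characteristic $p$, an affine variety with an \'etale map to $\A^N$ has a finite \'etale map to $\A^N$ \cite[Proposition~5.2]{Ach}. By Lemma~\ref{lem:efface}, the pullback of $\alpha$ under the retraction is effaceable on $Y$. Now restrict to $X$.
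\end{proof}

\begin{theorem}\label{thm:kpi1}
Let $X$ be a smooth affine variety in characteristic $p>0$, or an affine space in any characteristic. Then $H^i(\Pi_1^E(X),L)\to H^i(X,L)$ is bijective for every $L\in\Ind\Loc(X)$ and every $i$.
\end{theorem}
\begin{proof}
It suffices to show that $H^i(X,J)=0$ for $J$ injective and $i>0$. Any class comes from a local system $L\to J$. By Lemma~\ref{lem:efface} or Proposition~\ref{prop:efface}, it is killed by some $L\hookrightarrow L'$. The map to $J$ extends to $L'$, so the class is zero.
\end{proof}

\section{Comparison Theorems}\label{sec:comparison}

All Weil theories in this section have the affine Lefschetz property.

\subsection{Comparison with Kweon's Cohomology}

Fix a variety $X$. The categories $\Rep(\Pi_1^E(U))=\Ind\Loc(U)$, for $U\subseteq X$ open, are abelian and locally finitely presentable. The restriction functors are exact and preserve colimits, so they have right adjoints $\Coind_V^U$. The same holds for pullback from $\Spec k$. These are the hypotheses of \cite[\S4]{Kw}.

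A \emph{presheaf} $\mathcal M$ consists of objects $\mathcal M(U)\in\Ind\Loc(U)$ and transitive maps $\mathcal M(U)|_V\to\mathcal M(V)$. It is a \emph{sheaf} if, for every open cover $\{V_a\}$ of $U$, the object $\mathcal M(U)$ is the equalizer of
\[ \prod_a\Coind_{V_a}^U\mathcal M(V_a)\rightrightarrows\prod_{a,b}\Coind_{V_a\cap V_b}^U\mathcal M(V_a\cap V_b). \]
We use the following results from \cite[\S\S4.2, 4.3, 4.5]{Kw}. Sheaves form a Grothendieck category. Sheafification is exact, and is a transfinite iteration of the plus construction. The functor $\mathcal M\mapsto\mathcal M(U)$ has an exact left adjoint, and so does the functor sending $\mathcal M$ to the Zariski sheaf $U\mapsto\Hom(\one,\mathcal M(U))$. Both therefore preserve injectives.

By definition, $H^\bullet_\Pi(X,-)$ are the derived functors of $\mathcal M\mapsto\Hom(\one,\mathcal M(X))$ on sheaves. For $L\in\Loc(X)$, put $\underline L(U)=L|_U$. This is a sheaf, because $V\mapsto H^0(V,N^\vee\otimes L)$ is a Zariski sheaf on $U$ for every $N\in\Loc(U)$. We write $\underline K$ for $\underline{\one}$.

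\begin{theorem}[Comparison Theorem]\label{thm:comparison}
Let $X$ be a smooth variety and $L\in\Loc(X)$. For every $i\ge0$, there is a natural isomorphism
\[ H^i_\Pi(X,\underline L)\xrightarrow{\sim}H^i(X,L). \]
\end{theorem}
\begin{proof}
Since $\Ind\Loc(U)$ is a full subcategory of $\Dh(U)$, a presheaf $\mathcal M$ defines a presheaf of complexes $U\mapsto\RG(U,\mathcal M(U))$ in degrees $\ge0$. Let $\mathbb H^i(\mathcal M)$ be its Zariski hypercohomology on $X$. This is a $\delta$-functor on presheaves. By Zariski descent, $\mathbb H^i(\underline L)=H^i(X,L)$.

Suppose that $\mathcal M$ has zero sheafification. Then any map $N\to\mathcal M(U)$ from a local system is locally zero, meaning that $N|_V\to\mathcal M(V)$ vanishes for the members $V$ of some cover. Indeed, by compactness of $N$, a map that becomes locally zero after one plus construction is already locally zero, and the same is true at limit stages. Every class in $H^q(U,\mathcal M(U))$ comes from such an $N$, so it is locally zero. Hence $\mathbb H^\bullet(\mathcal M)=0$. It follows that $\mathbb H^\bullet$ is a $\delta$-functor on sheaves, and there $\mathbb H^0(\mathcal M)=\Hom(\one,\mathcal M(X))$.

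It remains to prove that $\mathbb H^i(\mathcal I)=0$ for an injective sheaf $\mathcal I$ and $i>0$. Let $\alpha\in H^q(U,\mathcal I(U))$ with $q>0$. It comes from a class with coefficients in a local system $N\to\mathcal I(U)$. By Proposition~\ref{prop:efface}, $U$ is covered by open subsets $S$ on which that class is killed by some $N|_S\hookrightarrow N'$. As $\mathcal I(S)$ is injective, $N|_S\to\mathcal I(S)$ extends to $N'$. So $\alpha$ is locally zero. Thus $\mathbb H^i(\mathcal I)$ is the cohomology of the injective Zariski sheaf $U\mapsto\Hom(\one,\mathcal I(U))$, and it vanishes for $i>0$.
\end{proof}

\subsection{Comparison between Weil Theories}

Let $k_0\subseteq k$ be an algebraically closed subfield. The \emph{restriction} of $E$ is the Weil theory $E_0(X)=E(X\otimes_{k_0}k)$ over $k_0$. It has the affine Lefschetz property. Write $\D_0$ for its categories of modules.

By (D3), $\D_0(\Spec k)$ is the colimit of the $\D_0(\Spec A)$ over the smooth $k_0$-subalgebras $A\subseteq k$. By Theorem~\ref{thm:tstructure} and Proposition~\ref{prop:tannakian}, it has a bounded t-structure whose heart $\mathcal A$ is a rigid abelian tensor category with $\End(\one)=K$. The spectrum $\mathcal E_0$ is the pushforward of $\mathcal E$. Extension of scalars along the counit $\mathcal E_0|_k\to\mathcal E$ gives a monoidal functor
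\[ \omega_E\colon\D_0(\Spec k)\to\D(k)=D^b(K). \]

\begin{lemma}\label{lem:fiber}
The functor $\omega_E$ is t-exact, and hence restricts to a fiber functor on $\mathcal A$.
\end{lemma}
\begin{proof}
Let $M\le0$. As in Lemma~\ref{lem:dense}, it is a summand of the pullback of an object $\le0$ over the perfect closure of a rational function field over $k_0$. By Theorem~\ref{thm:generic}, it is therefore a summand of a finite extension of objects $h(V)[m]$, with $V$ smooth affine over $k$ and $m\ge\dim V$. The affine Lefschetz property of $E$ gives $\omega_E(M)\le0$. Left t-exactness follows by duality.
\end{proof}

\begin{theorem}\label{thm:rigidity}
Let $E$ and $E'$ be $K$-linear Weil theories over $k$ with equivalent restrictions to $k_0$. Then there are a field extension $K'/K$ and an isomorphism
\[ H^\bullet_E\otimes_KK'\cong H^\bullet_{E'}\otimes_KK' \]
of graded tensor functors on constructible motives over $k$. In particular, $E$ and $E'$ give the same Betti numbers on all varieties and the same homological equivalence.
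\end{theorem}
\begin{proof}
By Lemma~\ref{lem:fiber}, the two realizations of a motive $M$ are obtained by applying $\omega_E$ and $\omega_{E'}$ to the graded object $\cH^\bullet(\mathcal E_0\otimes M)$ of $\mathcal A$. The tensor isomorphisms between two fiber functors form a nonempty affine scheme \cite[Theorem~3.2]{DeM}. Take $K'$ to be one of its residue fields.
\end{proof}

\begin{theorem}\label{thm:hardlefschetz}
Let $k$ have characteristic $p>0$, and let $X$ be smooth projective of pure dimension $n$ with an ample class $\eta$. Then
\[ \eta^i\colon H^{n-i}_E(X)\to H^{n+i}_E(X) \]
is bijective for all $i\ge0$. Moreover, $\dim_KH^i_E(X)=\dim_{\Q_\ell}H^i(X,\Q_\ell)$ for all $i$ and all $\ell\ne p$.
\end{theorem}
\begin{proof}
Take $k_0=\overline{\mathbb F}_p$. Katz and Messing \cite{KM} prove both statements over finite fields for any cohomology theory with Poincar\'e duality, the weak Lefschetz theorem, and the cohomological formula for the zeta function. The first and third hold for every Weil theory. The second follows from the affine Lefschetz property by duality. So both statements hold for $E_0$.

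Spread $(X,\eta)$ out to a smooth projective family $f\colon\mathcal X\to U$ over a smooth connected $k_0$-variety. The objects $L^i=\cH^i(f_*\one)$ are $E_0$-local systems. The map $\eta^i\colon L^{n-i}\to L^{n+i}$ is bijective on stalks, so it is an isomorphism. The rank of $L^i$ is the $\ell$-adic Betti number of a closed fiber, hence that of $X$. Finally, $H^i_E(X)=\omega_E(L^i)$ by Lemma~\ref{lem:fiber}.
\end{proof}

\section{Further Questions}\label{sec:questions}

\subsection*{Projective Weak Lefschetz}
Our hypothesis concerns all smooth affine varieties. The classical weak Lefschetz axiom concerns only complements of smooth hyperplane sections. We do not know whether the latter implies the former.

\subsection*{Independence of the Theory}
We have constructed one groupoid for each theory, rather than a single universal one. By Theorem~\ref{thm:rigidity}, theories that agree over $\overline{\Q}$ or $\overline{\mathbb F}_p$ can be compared over any larger algebraically closed field. Our method gives no comparison over these two fields themselves. Over $\overline{\mathbb F}_p$, such a comparison would imply that the Betti numbers of all varieties are independent of $\ell$.

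\end{document}
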